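\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,booktabs}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\id}{id}

\title[Cubic fourfolds with automorphisms]{Algebraic lattices and rationality of cubic fourfolds with a group of automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cubic fourfolds, automorphisms, rationality}

\begin{document}

\begin{abstract}
We determine the algebraic lattice of a very general cubic fourfold with an arbitrary group of symplectic automorphisms, and all the Hassett divisors that contain it. We prove that a group of automorphisms, symplectic or not, forces rationality unless it is one of twenty explicit cyclic actions. For each of these twenty, the very general invariant cubic is irrational. As a consequence, a finite group is the automorphism group of an irrational cubic fourfold if and only if it is cyclic of order dividing $32$ or $48$.
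\end{abstract}

\maketitle

\section{Introduction}

The automorphisms of smooth complex cubic fourfolds are now classified. Those of prime order are listed in \cite{GL}, the symplectic groups in \cite{LZ,Ko}, and the $156$ families with a prescribed full automorphism group in \cite{FWZ}. An automorphism of a cubic fourfold $X$ constrains the \emph{algebraic lattice} $A(X)=H^4(X,\Z)\cap H^{2,2}(X)$ and the \emph{transcendental lattice} $T(X)=A(X)^\perp$. Through these lattices it may force $X$ to be rational.

Billi, Grossi and Marquand \cite{BGM} compute both lattices for the general cubic with a symplectic automorphism of prime order $p\geq3$, and deduce that such cubics are rational. Pedrini \cite{Pe} obtains rationality for several larger symplectic groups. Involutions are treated in \cite{LPZ,Ma}, and non-symplectic automorphisms of order three in \cite{BG}. Ouchi \cite{Ou} proves that a cubic with more than two symplectic automorphisms has an associated K3 surface, but according to \cite{OA} this property alone does not imply rationality.

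In this paper we remove first the hypothesis on the order, and then the hypothesis that the action is symplectic. Write $\eta$ for the square of the hyperplane class, $\cC_d$ for the Hassett divisors, and $q_L$ for the discriminant form of an even lattice $L$. The types $\phi_p^i$ are recalled in Theorem~\ref{prime}.

\begin{theorem}\label{mainA}
Let $G\neq1$ be a group of symplectic automorphisms with coinvariant lattice $S_G$, and let $X$ be very general in the family of $G$.
\begin{enumerate}
\item Suppose that $G$ has an element of type $\phi_3^3$ or $\phi_3^4$. Then $A(X)$ is the index three overlattice of $\langle\eta\rangle\oplus S_G$ generated by the class of a plane, and $q_{S_G}\cong q_{A_2}\oplus(-q_{T(X)})$. The cubic $X$ lies on every nonempty Hassett divisor.
\item Otherwise $A(X)=\langle\eta\rangle\oplus S_G$ and $q_{T(X)}\cong q_{A_2}\oplus(-q_{S_G})$. If $|G|\geq3$, then $X\in\cC_d$ exactly when $6\mid d$ and $d\geq12$. If $|G|=2$, then $X\in\cC_d$ exactly when $12\mid d$.
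\end{enumerate}
\end{theorem}

The lattices $S_G$ are given in \cite{LZ}, so this determines $A(X)$ and the genus of $T(X)$. Embeddings of $S_G$ and actions on cohomology have been enumerated by computer in \cite{MM,FZ}. Our proof is uniform in $G$ and uses no such enumeration. It is the main step towards the following result, which covers all groups.

\begin{theorem}\label{mainB}
Let $G$ be any group of automorphisms of a smooth cubic fourfold.
\begin{enumerate}
\item If the action is not one of the twenty cyclic actions of Table~\ref{table}, then every member of the family of $G$ lies in $\cC_{14}\cup\cC_{42}$ and is rational.
\item If it is one of them, then the very general member $X$ has the lattices shown in Table~\ref{table}, satisfies $\Aut(X)=G$, and is irrational.
\end{enumerate}
\end{theorem}

Thus exactly twenty of the families of \cite{FWZ}, counting the one with trivial group, contain an irrational cubic.

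\begin{corollary}\label{groups}
A finite group is the automorphism group of an irrational smooth cubic fourfold if and only if it is cyclic of order dividing $32$ or $48$. The orders $32$ and $48$ are attained by the irrational cubics
\begin{gather*}
x_0^3+x_0x_1^2+x_1x_2^2+x_2x_3^2+x_3x_4^2+x_4x_5^2=0,\\
x_0^3+x_0x_1^2+x_1x_2^2+x_2x_3^2+x_3x_4^2+x_5^3=0.
\end{gather*}
A group of symplectic automorphisms forces rationality if and only if it has order at least three.
\end{corollary}

Singh \cite[Theorem 1.1]{Si} proves that a smooth cubic fourfold containing a plane is rational if and only if it has an associated K3 surface. Together with Theorem~\ref{mainB}, this gives a criterion with no generality assumption.

\begin{corollary}\label{criterion}
If $|\Aut(X)|$ does not divide $6$, then $X$ is rational if and only if it has an associated K3 surface.
\end{corollary}

\begin{remark}
The obstruction to rationality that we use is not new. It comes from the atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, who settle the case $A(X)=\langle\eta\rangle$, and from their refinements by Gu\'er\'e; see \cite{Gu} and \cite[\S2.4]{Si}. We do not decide the rationality of every special member of the five families in the first three rows of Table~\ref{table}.
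\end{remark}

\subsection*{Outline}
Section~\ref{prelim} fixes notation and recalls known results. Section~\ref{alg} computes $A(X)$ for symplectic groups. In Sections~\ref{planes} and~\ref{invol} we construct algebraic classes and finish the proof of Theorem~\ref{mainA}. In Section~\ref{all} we find the twenty actions and their lattices. Section~\ref{irr} proves irrationality.

\section{Preliminaries}\label{prelim}

\subsection{Lattices}
Root lattices are positive definite, $U$ is the hyperbolic plane, and $L(k)$ is $L$ with its form multiplied by $k$. We use the following facts; see \cite{CS} for the first two.
\begin{itemize}
\item[(L1)] $E_8$ has primitive vectors of every positive even square. The group $O(E_8)$ has two orbits on the nonzero classes of $E_8/2E_8$, distinguished by the square modulo $4$.
\item[(L2)] The squares in $E_6^\vee(3)$ are $\equiv0,4\pmod 6$, and they include $6$ and $10$. Every class of $E_6/3E_6^\vee$ of square $\equiv2\pmod3$ contains a root.
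\item[(L3)] $A_4$ represents every even $n\geq0$. Indeed $A_4\supset D_3\oplus\langle20\rangle$, and $D_3$ represents all even sums of three squares. The other even numbers are $4^j(32b+28)$, and $32b+8$ is a sum of three squares.
\item[(L4)] Let $s$ be an involution of a lattice containing $R\cong E_6(2)$ or $E_8(2)$. If $sw=\pm w$ for all $w\in R$ of square $4$, then $s=\pm\id$ on $R$. Indeed, vectors with different signs are orthogonal, and the root system is irreducible.
\end{itemize}

\subsection{Cubic fourfolds}
Cubic fourfolds $X=\{F=0\}$ are always smooth. The lattice $H^4(X,\Z)$ is unimodular, $\eta^2=3$, and $H^4_{prim}=\eta^\perp\cong U^2\oplus E_8^2\oplus A_2$. The finite group $\Aut(X)$ acts faithfully on it. The lattice $A_{prim}(X)=A(X)\cap\eta^\perp$ is positive definite and has no vector of square $2$. Two planes in $X$ have intersection number $0$, $1$, $-1$ or $3$ when they are disjoint, meet in a point, meet in a line or coincide.

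The closed subset $\cC_d$ of the moduli space consists of the cubics with a primitive rank two sublattice of $A(X)$ containing $\eta$ and of discriminant $d$. It is nonempty exactly when $d\geq8$ and $d\equiv0,2\pmod6$ \cite{Ha}. All cubics in $\cC_{14}\cup\cC_{42}$ are rational \cite{BRS,RS}. We say that $X$ has an \emph{associated K3 surface} if $T(X)$ is Hodge isometric to $T(S)(-1)$ for a projective K3 surface $S$. This holds exactly when $X\in\cC_d$ for some $d$ not divisible by $4$, by $9$, or by an odd prime $\equiv2\pmod3$; see \cite{Ha,AT} and \cite[\S2.1]{Si}.

\begin{lemma}\label{label}
If $a\in A(X)$ and $a\cdot v=\pm1$ for some $v\in H^4_{prim}$, then $X\in\cC_d$ for $d=d(a):=3a^2-(a\cdot\eta)^2$.
\end{lemma}
\begin{proof}
Suppose that $xa+y\eta$ is integral, with $x,y\in\Q$. Pairing with $v$ gives $x\in\Z$, and then $y\in\Z$. So $\langle\eta,a\rangle$ is primitive.
\end{proof}

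For $G\subset\Aut(X)$, let $\widetilde G$ be the group of linear lifts of its elements that preserve $F$. It is a central extension of $G$ by $\mu_3=\langle\omega\rangle$, and it splits uniquely over subgroups of order prime to $3$. An element is \emph{symplectic} if it acts trivially on $H^{3,1}(X)$, or equivalently if these lifts have determinant $1$. The symplectic elements form a subgroup $\Aut_S(X)$ with cyclic quotient.

The \emph{family of $G$} is the irreducible space of smooth $\widetilde G$-invariant cubics. Parallel transport in it preserves $\eta$ and the action of $G$. If its very general member lies in $\cC_d$, then so do all its members. Its periods fill an open subset of the fixed locus of $G$ in the period domain \cite[Theorem 1.1]{YZ}. In particular, if $G$ is symplectic, then $S_G=(H^4(X,\Z)^G)^\perp$ is contained in $A_{prim}(X)$, with equality for the very general member.

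\begin{theorem}[{\cite{GL}, \cite[Proposition 6.1]{YZ}}]\label{prime}
A subgroup of $\Aut(X)$ of prime order $p\geq5$ is symplectic, and $p\in\{5,7,11\}$. A subgroup of order $p=2,3$ has a generator with one of the following weights modulo $p$:
\[
\begin{array}{lll}
\phi_2^1:(0,0,0,0,0,1)&\phi_2^2:(0,0,0,0,1,1)&\phi_2^3:(0,0,0,1,1,1)\\
\phi_3^1:(0,0,0,0,0,1)&\phi_3^2:(0,0,0,0,1,1)&\phi_3^3:(0,0,0,0,1,2)\\
\phi_3^4:(0,0,0,1,1,1)&\phi_3^5:(0,0,0,1,1,2)&\phi_3^6,\phi_3^7:(0,0,1,1,2,2).
\end{array}
\]
The form $F$ has weight zero, except for $\phi_3^7$. The symplectic types are $\phi_2^2,\phi_3^3,\phi_3^4,\phi_3^6$.
\end{theorem}

An involution of type $\phi_2^1$ is called an \emph{Eckardt involution}.

\begin{theorem}\label{known}
\leavevmode
\begin{enumerate}
\item \cite{LPZ} An Eckardt involution has invariant lattice $E_6(2)\subset A_{prim}(X)$ and anti-invariant lattice $U^2\oplus D_4^3$ in $H^4_{prim}$. The cubic contains planes.
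\item \cite{Ma} A symplectic involution has coinvariant lattice $E_8(2)$ and invariant lattice $U^2\oplus E_8(2)\oplus A_2$ in $H^4_{prim}$.
\item \cite{Ma}, \cite[Proposition 4.13]{BG} A cubic with an automorphism of type $\phi_2^3$ or $\phi_3^7$ lies in $\cC_{14}$. In the second case this is because it contains two disjoint planes.
\item \cite{LZ,BGM} The coinvariant lattices of $\phi_3^3$ and $\phi_3^6$ are both isometric to the Coxeter--Todd lattice $K_{12}$.
\item \cite{LZ} A symplectic automorphism of order $4$ has weights $(0,0,2,2,1,3)$, with $F$ invariant. The general cubic with an automorphism of order $5$, $7$ or $11$ has $\Aut_S(X)$ equal to the dihedral group of order $10$, to $\Z/7\rtimes\Z/3$ or to $L_2(11)$, respectively.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{weights}
Let a diagonal matrix preserve $F$, and let $m(\zeta)$ be the multiplicity of its eigenvalue $\zeta$. Then $m(\zeta^{-2})\geq m(\zeta)$. Consequently an automorphism of type $\phi_3^1$, $\phi_3^5$ or $\phi_3^6$ is not a cube in $\Aut(X)$.
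\end{lemma}
\begin{proof}
At most $m(\zeta^{-2})$ partial derivatives of $F$ are nonzero on the $\zeta$-eigenspace, and their only common zero is the origin. This gives the inequality, in any number of variables.

The map $\zeta\mapsto\zeta^{-2}$ permutes cyclically the cube roots of $\omega$, and also those of $\omega^2$. So for the cube of a lift, both $\omega$ and $\omega^2$ have multiplicity divisible by $3$. Each of the three types has two multiplicities not divisible by $3$.
\end{proof}

\section{The algebraic lattice}\label{alg}

In this section $G$ is symplectic and $X$ is very general in its family. Thus $A(X)$ is the saturation of $\langle\eta\rangle\oplus S_G$. We read off the index from the degrees $a\cdot\eta$ of the invariant classes $a$.

\begin{lemma}\label{index}
The index of $\langle\eta\rangle\oplus S_G$ in $A(X)$ is $1$ if some class in $I=H^4(X,\Z)^G$ has degree prime to $3$. Otherwise it is $3$.
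\end{lemma}
\begin{proof}
By unimodularity, the orthogonal projection $H^4(X,\Z)\to I^\vee$ is surjective with kernel $S_G$. The lattice $A(X)$ is the preimage of $I^\vee\cap\Q\eta$. Since $\eta\in I$ and $\eta^2=3$, this group is $\frac13\Z\eta$ if $\eta\cdot I\subset3\Z$, and $\Z\eta$ otherwise.
\end{proof}

\begin{lemma}\label{sylow}
If all elements of order three in $G$ have type $\phi_3^6$, then there is a $G$-invariant class of degree prime to $3$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be a Sylow $3$-subgroup. By Lemma~\ref{weights} it has no element of order $9$. Hence every element of $\widetilde\Gamma\smallsetminus\mu_3$ has order $3$ and trace $0$. The character $\chi$ of $\widetilde\Gamma$ on $\C^6$ satisfies $\langle\chi,\chi\rangle=36/|\Gamma|$, so $|\Gamma|\leq9$.

If $|\Gamma|=9$, then $\langle\chi,\chi\rangle=4<6$, so $\widetilde\Gamma$ is not abelian. It is therefore the Heisenberg group of order $27$, and $\C^6$ is twice its irreducible representation with the given central character. In every case, $\widetilde\Gamma$ is conjugate to a subgroup of the group generated by $\operatorname{diag}(1,\omega,\omega^2)$ and a cyclic permutation, acting simultaneously on $(x_0,x_1,x_2)$ and $(x_3,x_4,x_5)$.

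This group preserves the Fermat form and the plane $x_0+x_3=x_1+x_4=x_2+x_5=0$ in the Fermat cubic. Parallel transport in the family of $\Gamma$ gives a $\Gamma$-invariant class $a\in H^4(X,\Z)$ of degree $1$. The class $\sum_{g\in G/\Gamma}ga$ is $G$-invariant of degree $[G:\Gamma]$.
\end{proof}

\begin{proposition}\label{lattices}
The lattice $A(X)$ and the form $q_{T(X)}$ are as stated in Theorem~\ref{mainA}.
\end{proposition}
\begin{proof}
In case (1), $X$ contains a plane by Proposition~\ref{maximal} below. Its class has degree $1$, so it is not in $\langle\eta\rangle\oplus S_G$. By Lemma~\ref{index} it generates the quotient, which has order $3$. In case (2), apply Lemmas~\ref{sylow} and~\ref{index}.

At a prime $p\neq3$ the lattice $H^4_{prim}$ is even and unimodular, so the $p$-parts of $q_{T(X)}$ and $-q_{S_G}$ agree. At $p=3$ the quadratic form is determined by the bilinear form $b$, and $b_{T(X)}=-b_{A(X)}$. Since $b_{A_2}=\langle-\frac13\rangle$, this settles case (2). In case (1) the glue vector is $\frac13\eta+\gamma$, where $\gamma\in S_G^\vee/S_G$ has order $3$ and square $-\frac13$ modulo $\Z$. Then $b_{S_G}=\langle\gamma\rangle\oplus\gamma^\perp$ and $b_{A(X)}\cong\gamma^\perp$, as required.
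\end{proof}

\section{Cubic fourfolds containing planes}\label{planes}

The $81$ planes used in the next proof were found in \cite{BGM}.

\begin{proposition}\label{maximal}
A cubic $X$ with an automorphism of type $\phi_3^2$, $\phi_3^3$ or $\phi_3^4$ contains planes and lies on every nonempty Hassett divisor.
\end{proposition}
\begin{proof}
For $\phi_3^2$ we can write $F=f(x_0,\dots,x_3)+x_4^3+x_5^3$. For $\phi_3^4$ we can write $F$ as a sum of two ternary cubics in Hesse form. In both cases $X$ also has an automorphism of type $\phi_3^3$. So we may assume that
\[
F=f+x_4^3+x_5^3-3x_4x_5y=(f-y^3)+l_1l_2l_3,\qquad l_i=y+\omega^ix_4+\omega^{-i}x_5,
\]
where $f$ is cubic and $y$ is linear in $x_0,\dots,x_3$. The section $X\cap\{l_i=0\}$ is a cone over the surface $\Sigma=\{f=y^3\}\subset\PP^3$. This surface is smooth, because hyperplane sections of $X$ have isolated singularities.

For a line $\ell\subset\Sigma$, let $P_i(\ell)$ be the plane over $\ell$ in the $i$-th cone. The intersection $P_i(\ell)\cap P_j(\ell')$ is isomorphic to $\ell\cap\ell'$ if $i\neq j$, and is the cone over it if $i=j$. Therefore
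\[
P_i(\ell)\cdot P_j(\ell')=\ell\cdot\ell'\quad(i\neq j),\qquad P_i(\ell)\cdot P_i(\ell')=1-2\,\ell\cdot\ell'.
\]

Write $\Sigma$ as a blow-up of $\PP^2$ with exceptional lines $e_1,\dots,e_6$, and let $c$ be the line coming from the conic through the first five points. Put $P_i=P_i(e_6)$ and $P_i'=P_i(c)$. Then $P_i\cdot P'_j=\delta_{ij}$, and $P_i\cdot P_j=P'_i\cdot P'_j=-1$ for $i\neq j$. In each column below, $v\cdot\eta=0$ and $a\cdot v=\pm1$:
\[
\begin{array}{c|cccc}
a&P_1&P_1-P'_1&P_1+P'_2&P_1-P'_2\\
v&P_2-P'_2&P_1-P'_2&P_2-P_3&P_1-P'_1\\\hline
d(a)&8&12&14&18
\end{array}
\]

Now let $x=\sum_{j=1}^5n_jP_1(e_j)$ with $\sum n_j=0$. This class is orthogonal to $\eta$ and to all $P_i,P'_i$. By (L3), its square $2\sum n_j^2$ takes every value $4k$ with $k\geq0$. We have $(a+x)\cdot v=\pm1$ and $d(a+x)=d(a)+12k$. Lemma~\ref{label} now gives every $d\geq8$ with $d\equiv0,2\pmod6$.
\end{proof}

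\begin{corollary}\label{three}
A cubic with a symplectic automorphism of order three lies in $\cC_{6k}$ for all $k\geq2$.
\end{corollary}
\begin{proof}
Only $\phi_3^6$ remains. On a very general cubic of type $\phi_3^3$, the classes $a+x$ and $v$ from the second and fourth columns lie in $A_{prim}\cong K_{12}$. So for each $k\geq2$ there are $a',v\in K_{12}$ with $a'^2=2k$ and $a'\cdot v=\pm1$. Apply Theorem~\ref{known}(4) and Lemma~\ref{label}.
\end{proof}

\section{Cubic fourfolds with a symplectic involution}\label{invol}

\begin{lemma}\label{coset}
Let $s$ be a symplectic involution of $X$. If some $w\in A_{prim}(X)$ satisfies $w^2=4$ and $sw\neq\pm w$, then $X\in\cC_{6k}$ for all $k\geq2$.
\end{lemma}
\begin{proof}
Let $E\cong E_8(2)$ be the coinvariant lattice and put $e=w-sw\in E$. Since $e^2+(w+sw)^2=16$, we have $0<e^2<16$, so $e\notin2E$. Also $w\cdot x=\frac12e\cdot x$ for all $x\in E$.

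Fix $j\geq0$. By (L1) there is a primitive vector $u=e+2x\in E$ with $u^2=e^2+8j$. Since $E_8$ is unimodular, there is $v\in E$ with $u\cdot v=2$. Then
\[
(w+x)^2=4+\tfrac14(u^2-e^2)=4+2j,\qquad (w+x)\cdot v=\tfrac12u\cdot v=1.
\]
Lemma~\ref{label} gives $X\in\cC_{12+6j}$.
\end{proof}

\begin{proposition}\label{two}
The cubic $X$ lies in $\cC_{6k}$ for all $k\geq2$ if it has
\begin{enumerate}
\item two distinct symplectic involutions, or
\item a symplectic automorphism of order four, or
\item two distinct commuting Eckardt involutions.
\end{enumerate}
\end{proposition}
\begin{proof}
In each case we verify the hypothesis of Lemma~\ref{coset}.

(1) Let $s,t$ be the involutions, with coinvariant lattices $E_s,E_t$. If $s=-\id$ on $E_t$, then $E_s=E_t$ and $s=t$. If $s=\id$ on $E_t$, then $E_s\perp E_t$, and $st$ is a symplectic involution with coinvariant lattice of rank $16$. Both are impossible, so (L4) provides $w$.

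(2) By Theorem~\ref{known}(5) there is a single family. It contains the Fermat cubic with the permutation $g=(0\,1\,2\,3)(4\,5)$. Consider the plane $P$ below and its translates:
\begin{align*}
P&:\ x_0+x_4=x_2+x_5=x_1+\omega x_3=0,\\
gP&:\ x_1+x_5=x_3+x_4=x_2+\omega x_0=0,\\
g^2P&:\ x_2+x_4=x_0+x_5=x_3+\omega x_1=0.
\end{align*}
The plane $P$ meets each of the other two in one point, so any two planes of its orbit have intersection number $1$. The class $w=P-gP$ lies in $S_{\langle g\rangle}$ and satisfies $w^2=4$ and $w\cdot g^2w=0$. These properties are preserved by parallel transport to $X$.

(3) Let $\sigma,\sigma'$ be the involutions. Then $s=\sigma\sigma'$ is a symplectic involution. By Theorem~\ref{known}, the traces of $1,\sigma,\sigma',s$ on $H^4_{prim}$ are $22,-10,-10,6$. Their common invariant lattice thus has rank $2$. So $s\neq\pm\id$ on the invariant lattice $E_6(2)$ of $\sigma$, and (L4) provides $w$.
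\end{proof}

In case (3), rationality was already shown by Gammelgaard; see \cite[\S5]{BGM}.

\begin{corollary}\label{sympl}
If $|\Aut_S(X)|\geq3$, then $X\in\cC_{6k}$ for all $k\geq2$. In particular $X\in\cC_{42}$.
\end{corollary}
\begin{proof}
The group contains two involutions or an element of order $3$, $4$, $5$, $7$ or $11$. By Theorem~\ref{known}(5), the last three orders reduce to the earlier cases for the general member of the corresponding family, and $\cC_{6k}$ is closed. Apply Corollary~\ref{three} and Proposition~\ref{two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainA}]
By Propositions~\ref{lattices} and~\ref{maximal}, only the divisors in case (2) remain. There $A(X)=\langle\eta\rangle\oplus S_G$, so the discriminants are the numbers $3v^2$ with $v\in S_G$ primitive. They are multiples of $6$ and at least $12$. For $|G|\geq3$ all such numbers occur, by Corollary~\ref{sympl}. For $|G|=2$ we have $S_G\cong E_8(2)$, and (L1) gives exactly the positive multiples of $12$.
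\end{proof}

\section{Arbitrary groups of automorphisms}\label{all}

Each row of Table~\ref{table} describes a cyclic group of order $n$ by the weights of a generator preserving $F$. The entry $\dim$ is the dimension of its family in moduli. Eight rows also have an entry $\dim^+$. Such a row gives a second action, of order $3n$ and with a family of dimension $\dim^+$: one adjoins the automorphism of type $\phi_3^1$ that multiplies one coordinate of weight $0$ by $\omega$. This makes twenty actions in total.

\begin{table}[ht]
\caption{The actions that do not force rationality, and the lattices of the very general member.}\label{table}
\centering\small
\begin{tabular}{rlrrll}
\toprule
$n$&weights modulo $n$&$\dim$&$\dim^+$&$A_{prim}(X)$&$T(X)$\\
\midrule
1&$(0,0,0,0,0,0)$&20&10&$0$&$U^2\oplus E_8^2\oplus A_2$\\
2&$(0,0,0,0,1,1)$&12&6&$E_8(2)$&$U^2\oplus E_8(2)\oplus A_2$\\
3&$(0,0,0,1,1,2)$&7&--&$E_6^\vee(3)$&$U\oplus U(3)\oplus E_6\oplus A_2^3$\\
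\midrule
2&$(1,0,0,0,0,0)$&14&7&$E_6(2)$&$U^2\oplus D_4^3$\\
4&$(1,2,0,0,0,0)$&7&3&$E_6(2)$&$U^2\oplus D_4^3$\\
4&$(1,2,0,0,0,2)$&7&3&$E_6(2)$&$U^2\oplus D_4^3$\\
8&$(1,6,4,0,0,0)$&3&1&$E_6(2)$&$U^2\oplus D_4^3$\\
8&$(1,6,4,0,0,2)$&3&1&$E_6(2)$&$U^2\oplus D_4^3$\\
8&$(1,6,4,0,0,4)$&3&--&$E_6(2)$&$U^2\oplus D_4^3$\\
16&$(1,14,4,8,0,0)$&1&0&$E_6(2)$&$U^2\oplus D_4^3$\\
16&$(1,14,4,8,0,12)$&1&--&$E_6(2)$&$U^2\oplus D_4^3$\\
32&$(1,30,4,24,16,0)$&0&--&$E_6(2)$&$U^2\oplus D_4^3$\\
\bottomrule
\end{tabular}
\end{table}

The lattices of non-symplectic automorphisms of order three are computed in \cite{BG}. We include a short argument for the one we need.

\begin{lemma}\label{five}
Let $\phi$ have type $\phi_3^5$. Then $H^4(X,\Z)^\phi=\langle\eta\rangle\oplus L$, where $L\cong E_6^\vee(3)$ is algebraic. Its orthogonal complement is $U\oplus U(3)\oplus E_6\oplus A_2^3$.
\end{lemma}
\begin{proof}
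The fixed locus is a smooth plane cubic and three points. By the Lefschetz formula, $L=(H^4_{prim})^\phi$ has rank $6$. It is algebraic because $\phi$ is not symplectic. Every $x\in L^\vee$ is the projection of some $y\in H^4(X,\Z)$, so
\[
3x=y+\phi y+\phi^2y-(y\cdot\eta)\eta\in L.
\]
Hence $\det L=3^a$, and $L^\vee(3)$ is an even lattice of determinant $3^{6-a}$. The minimum of $L$ is at least $4$, and Hermite's constant satisfies $\gamma_6^6=64/3$. Thus $\det L\geq192$. There is no even unimodular definite lattice of rank $6$, so $a=5$ and $L^\vee(3)\cong E_6$.

If $\langle\eta\rangle\oplus L$ were not primitive, there would be an integral class $\frac13\eta+\gamma$ with $\gamma\in L^\vee$ and $\gamma^2\equiv\frac23\pmod\Z$. By (L2) we could take $\gamma^2=\frac23$. This would put $X$ in $\cC_2=\emptyset$.

The complement is therefore even and $3$-elementary, of signature $(14,2)$ and length $6$. These data determine it \cite[Chapter 15]{CS}.
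\end{proof}

\begin{lemma}\label{six}
If $\phi$ has type $\phi_3^5$ and commutes with an involution of type $\phi_2^1$ or $\phi_2^2$, then $X\in\cC_{42}$.
\end{lemma}
\begin{proof}
The involution gives a $\phi$-stable sublattice $R\cong E_6(2)$ or $E_8(2)$ of $A_{prim}(X)$. It has vectors of square $8$, so $R\not\subset L$ by (L2). Hence $\phi e\neq e$ for some $e\in R$ of square $4$, and $e\cdot\phi e\in\{2,0,-2\}$.

In the first two cases put $u=e-\phi e$. In the last case $e+\phi e+\phi^2e$ has square zero, so it vanishes, and we put $u=e$. In all cases $u\perp L$ and $u^2\in\{4,8\}$. By (L2) there is $v\in L$ with $(u+v)^2=14$. The lattice $\langle\eta,u+v\rangle$ has squarefree discriminant $42$, so it is primitive.
\end{proof}

\begin{proposition}\label{list}
If $X\notin\cC_{14}\cup\cC_{42}$, then every subgroup $G\subset\Aut(X)$ is one of the twenty actions.
\end{proposition}
\begin{proof}
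\emph{Step 1: $\Aut(X)$ is cyclic.}
By Corollary~\ref{sympl}, the normal subgroup $\Aut_S(X)$ has order at most $2$. It is central with cyclic quotient, so $\Aut(X)$ is abelian and its odd part is cyclic. By Theorem~\ref{known}(3) and Proposition~\ref{maximal}, the elements of prime order have type $\phi_2^1$, $\phi_2^2$, $\phi_3^1$ or $\phi_3^5$. A subgroup $(\Z/2)^2$ would contain two Eckardt involutions, contrary to Proposition~\ref{two}. So $\Aut(X)$ is cyclic.

By Lemma~\ref{weights} its order is $2^a$ or $3\cdot2^a$. By Lemma~\ref{six} the order is $3$ if $\phi_3^5$ occurs. From now on, $m_j$ denotes the multiplicity of the weight $j$.

\emph{Step 2: a symplectic involution is not a square.}
Suppose it is $g^2$, and consider the weights of $g$ modulo $4$. We have $m_1+m_3=2$ and $m_0+m_2=4$, and Lemma~\ref{weights} gives $m_0\geq m_2\geq\max(m_1,m_3)$. Up to inverting $g$, there are three possibilities for $(m_0,m_1,m_2,m_3)$.
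\begin{itemize}
\item For $(2,1,2,1)$, the element $g$ is symplectic.
\item For $(3,1,1,1)$, let $y,u,z$ be the coordinates of weights $1,2,3$. By smoothness we can scale them so that the terms of $F$ involving $y,z$ are $u(y^2+z^2)+yzl$, with $l$ linear of weight $0$. Exchanging $y$ and $z$ gives an automorphism that does not commute with $g$.
\item For $(2,2,2,0)$, the terms involving the coordinates $y_0,y_1$ of weight $1$ are $u_0r_0(y)+u_1r_1(y)$, where the quadrics $r_0,r_1$ have no common root. In suitable coordinates this is $u_0y_0^2+u_1y_1^2$, so $X$ has two Eckardt involutions.
\end{itemize}
Each case contradicts Step 1.

\emph{Step 3: $2$-groups containing an Eckardt involution.}
Let the order be $n=2^a$. A generator has exactly one odd weight, and we choose the generator for which this weight is $1$. By Lemma~\ref{weights}, the $a+1$ distinct weights $1,-2,4,\dots,(-2)^a=0$ all occur. Thus $a\leq5$. The other $5-a$ weights are even, and the inequalities $m_{-2j}\geq m_j$ leave the following choices for them:
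\[
\begin{array}{c|c|c|c}
n=2&n=4&n=8&n=16\\\hline
(0,0,0,0)&(0,0,0),\ (0,0,2)&(0,0),\ (0,2),\ (0,4)&(0),\ (12),\ (6)
\end{array}
\]
In the very last case, consider the line whose coordinates have weights $6$ and $14$. Only the derivative with respect to the coordinate of weight $4$ can be nonzero on it, so $X$ would be singular. The other cases, together with $n=32$, are the last nine rows of Table~\ref{table}.

\emph{Step 4: adjoining $\phi_3^1$.}
If $G$ contains $\phi_3^1$, then $F=y^3+f$ with $f$ a smooth form in five variables. The $2$-part of $G$ fixes $y$ and preserves $f$. So after deleting one weight $0$, the inequalities of Lemma~\ref{weights} must still hold. This excludes the three rows with $n\geq8$ and no entry $\dim^+$.
\end{proof}

\begin{proposition}\label{general}
Each of the twenty families is nonempty. Its very general member $X$ has the lattices of Table~\ref{table}, has no associated K3 surface, and satisfies $\Aut(X)=G$.
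\end{proposition}
\begin{proof}
\emph{Existence.}
The forms $x_0^3+x_0x_1^2+\dots+x_{k-1}x_k^2$ with $k\geq0$ are smooth. Their sums in disjoint sets of variables realize all the actions, once we also have smooth forms with weights $(1,6,4,0,2)$ modulo $8$ and $(1,14,4,8,0,12)$ modulo $16$. For these we use the linear system spanned by the monomials
\[
a^3,\quad ab^2,\quad bc^2,\quad bc'^2,\quad acc',\quad cy^2,\quad yz^2,
\]
omitting $z$ in the first case. On its base locus $a=bc=bc'=cy=yz=0$. There the derivatives of the sum of the monomials include $b^2+cc'$, $c^2+c'^2$, $y^2$ and $z^2$, which have no common zero on the base locus. By Bertini's theorem the general member is smooth.

\emph{Lattices.}
Let $T_0\subset H^4_{prim}$ be the lattice in the last column, given by Theorem~\ref{known} or Lemma~\ref{five}. It contains $T(X)$. The automorphism $\phi_3^1$ fixes no nonzero primitive class, because the quotient of $X$ by it is $\PP^4$. It follows that the eigenvalues of a generator of $G$ on $T_0$ are all primitive $N$-th roots of unity. Here $N=|G|/2$ in the second row and $N=|G|$ in the others.

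The periods of the family span one eigenspace of $T_0\otimes\C$. A class of $T_0$ orthogonal to this eigenspace is orthogonal to its Galois conjugates, so it is zero. Hence $T(X)=T_0$ for very general $X$. The dimension of the family is $\rank T_0-2$ if $N\leq2$, and $\rank T_0/\varphi(N)-1$ otherwise.

\emph{K3 surfaces.}
In the first row $X$ lies on no $\cC_d$. If $a\in A(X)$, then $3d(a)$ is the square of $3a-(a\cdot\eta)\eta\in A_{prim}(X)$. So every discriminant is divisible by $4$ when $A_{prim}(X)$ is $E_6(2)$ or $E_8(2)$. In the third row, Lemma~\ref{five} and (L2) give $d=6k$ with $k\equiv0,2\pmod3$. Then $d$ is divisible by $9$, by $4$ or by an odd prime $\equiv2\pmod 3$. So $X$ has no associated K3 surface.

\emph{The full group.}
In particular $X\notin\cC_{14}\cup\cC_{42}$, so $\Aut(X)$ is one of the twenty actions. Only one of them contains $\phi_3^5$. Among the others, the dimension drops whenever the order is replaced by a proper multiple. Hence $\Aut(X)=G$.
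\end{proof}

\section{Irrationality}\label{irr}

\begin{theorem}\label{K3}
A rational cubic fourfold has an associated K3 surface.
\end{theorem}

This integral form of the main result of \cite{Gu} is derived in \cite[\S2.4 and Proposition 3.13]{Si} from further work of Gu\'er\'e, and is applied there to cubics containing a plane. We need it also for cubics without planes, so we give a direct proof from Iritani's blow-up theorem. The strategy is that of \cite{KKPY}, and the use of the Jordan form follows \cite{Gu}.

Below, $Y$ is a smooth projective variety which either is a rational fourfold or has dimension at most two. Its even cohomology splits as $H(Y)=\Hdg(Y)\oplus T(Y)_\C$. Here $\Hdg(Y)$ is the complex span of the rational Hodge classes, and $T(Y)$ is the lattice of integral classes orthogonal to it, modulo torsion. The lattice $T(Y)$ lies in the middle degree. Curve classes $\beta$ are taken modulo torsion.

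For $\tau=\sum\tau_i\alpha_i\in\Hdg(Y)$, let $\kappa_Y(\tau)$ be big quantum multiplication at $\tau$ by the Euler field $c_1(Y)+\sum(1-\frac12\deg\alpha_i)\tau_i\alpha_i$. Let $\tau_0$, $\tau_{(2)}$ and $\tau'$ be the parts of $\tau$ of degree $0$, $2$ and at least $4$. The unit, divisor and dimension axioms give
\begin{equation}\label{kappa}
\kappa_Y(\tau)=\tau_0\id+\sum_\beta Q^\beta e^{\tau_{(2)}\cdot\beta}\kappa_\beta(\tau'),
\end{equation}
where each $\kappa_\beta$ is polynomial in $\tau'$. Put $\kappa_Y=\sum Q^\beta\kappa_\beta(\tau')$. This is a matrix over the domain $R_Y=\C[\tau'][\![Q]\!]$, where all completions are graded. Let $\K_Y$ be an algebraic closure of the fraction field of $R_Y$.

For an eigenvalue $\lambda\in\K_Y$ of $\kappa_Y$, let $H_\lambda$ be its generalized eigenspace and put $T_\lambda=T(Y)\cap H_\lambda$. Since $\kappa_Y$ commutes with the Hodge group, $T_\lambda$ is a Hodge substructure. When $T_\lambda\neq0$, we call \emph{block} the pair formed by the Jordan type of $(\kappa_Y-\lambda)|_{H_\lambda}$ and the Hodge isometry class of $T_\lambda$. For a surface we use $T_\lambda(-1)$ instead.

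Let $\widetilde Y\to Y$ be the blow-up of a smooth connected subvariety $Z$ of codimension $r\geq2$, with exceptional divisor $D$. Then $T(\widetilde Y)=T(Y)\oplus T(Z)(-1)$, and $T(Z)=0$ unless $Z$ is a surface. Recall that the quantum connection is $z\partial_z-z^{-1}\kappa+\mu$ in the direction $z$, where $\mu=\frac12(\deg-\dim)$. Along a derivation $\delta$ of the parameters it is $\delta+z^{-1}M$, where $M$ is quantum multiplication by the corresponding class.

\begin{theorem}[{\cite[Theorem 5.18]{Ir1}, \cite[\S\S1--3]{Ir2}}]\label{iritani}
Let $B=\C[q^{\pm1/s}][\![Q,\tilde\tau]\!]$, where $\tilde\tau\in\Hdg(\widetilde Y)$, $\deg q=2(r-1)$, and $s$ is $r-1$ for $r$ even and $2(r-1)$ for $r$ odd. Send the Novikov monomials of $\widetilde Y$ and $Z$ to $Q^{\bar\beta}q^{-D\cdot\beta}$ and $Q^{\bar\beta}q^{-c_1(N_{Z/Y})\cdot\beta/(r-1)}$, where $\bar\beta$ is the image of $\beta$ in $Y$. There is a homogeneous invertible formal change of variables
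\[
\tilde\tau\mapsto(\tau,\varsigma_1,\dots,\varsigma_{r-1})\in\Hdg(Y)\oplus\Hdg(Z)^{r-1},
\]
and there is an isomorphism $\Psi\colon H(\widetilde Y)\to H(Y)\oplus H(Z)^{r-1}$ over $B[\![z]\!]$, with the following properties.
\begin{enumerate}
\item $\Psi$ identifies the quantum connection of $\widetilde Y$ with the sum of the pull-backs of those of $Y$ and $Z$. It commutes with the Hodge group.
\item With $\deg z=2$, its components in $H(Y)$ and $H(Z)$ are homogeneous of degree $0$ and $-r$.
\item At $Q=\tilde\tau=0$, the $H(Y)$-component of $\Psi(\alpha)$ is $\alpha+O(q^{-1})$ for $\alpha\in H(Y)$. If $r=2$, then there $\Psi=\id\oplus\,c\id+O(q^{-1})$ on $H(\widetilde Y)=H(Y)\oplus H(Z)$, with $c\in\C^*$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{constant}
The restriction of $\Psi$ to $T(Y)\oplus T(Z)$ is the constant map $\id\oplus\,c\id$.
\end{lemma}
\begin{proof}
By equivariance, $\Psi$ and the connections restrict to the transcendental parts, and we work only there. On these parts $\mu=0$, and the cup product with a Hodge class of positive degree is zero.

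Let $\Psi_0$ be the value at $Q=\tilde\tau=0$. Its entries have degree zero by (2), so $\Psi_0|_{z=0}=\id\oplus\,c\id$ by (3). By (1),
\[
z^2\partial_z\Psi_0=\kappa\Psi_0-\Psi_0\tilde\kappa,
\]
where $\kappa$ and $\tilde\kappa$ are the Euler operators of the target and the source at $Q=\tilde\tau=0$. At $Q=0$ the products of $Y$ and $Z$ are the cup products, so $\kappa=u\id\oplus\,u'\id$ for scalars $u,u'$. Setting $z=0$ gives $\tilde\kappa=\kappa$. Hence the diagonal components of $\Psi_0$ are constant. An off-diagonal component $b$ satisfies $z^2\partial_zb=\pm(u-u')b$ and $b|_{z=0}=0$. Looking at its lowest term in $z$ shows that $b=0$. Thus $\Psi_0=\id\oplus\,c\id$.

Fix an ample class $h$ on $Y$. Let $\delta$ be the derivation that kills $q$ and multiplies $Q^\beta\tilde\tau^m$ by its weight $h\cdot\beta+|m|$. By (1),
\[
z\,\delta\Psi=\Psi\widetilde M-M\Psi,
\]
with $M$ and $\widetilde M$ independent of $z$. Their parts of weight zero are cup products with pull-backs of $h$. For $\widetilde Y$ this follows from the divisor axiom, since $h$ has degree zero on contracted curves. These parts therefore vanish.

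Expand $\Psi=\sum\Psi_k$ by weight. If $k\geq1$ and $\Psi_j=0$ for $0<j<k$, then $kz\Psi_k=\Psi_0\widetilde M_k-M_k\Psi_0$. The left side is divisible by $z$ and the right side is independent of $z$. So $\Psi_k=0$, and we conclude by induction.
\end{proof}

\begin{lemma}\label{blocks}
The blocks of $\widetilde Y$ are those of $Y$ together with those of $Z$.
\end{lemma}
\begin{proof}
The matrix $\Psi|_{z=0}$ conjugates $\kappa_{\widetilde Y}(\tilde\tau)$ to $\kappa_Y(\tau)\oplus\bigoplus_j\kappa_Z(\varsigma_j)$ over the domain $B$. By \eqref{kappa}, each of these operators is a scalar plus the image of $\kappa_{\widetilde Y}$, $\kappa_Y$ or $\kappa_Z$ under a homomorphism from $R_{\widetilde Y}$, $R_Y$ or $R_Z$ to $B$.

These homomorphisms are injective. For $\widetilde Y$, the class $\beta$ is determined by $\bar\beta$ and $D\cdot\beta$. For $Y$ and $Z$, take as coordinates on $B$ the variables $\tau,\varsigma_j$ minus their values at $Q=\tilde\tau=0$. The polynomial coefficients are then merely translated, which settles the case of $Y$. For $Z$, only finitely many effective $\beta$ have a given image $\bar\beta$, and their exponential factors in \eqref{kappa} are linearly independent. So all blocks can be computed over an algebraic closure of the fraction field of $B$.

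The degree zero coordinates of $\tau,\varsigma_1,\dots,\varsigma_{r-1}$ are independent variables, and each enters only as the scalar term of its own summand. Hence different summands have no common eigenvalue. Each generalized eigenspace for $\widetilde Y$ is thus identified with one for $Y$ or for a copy of $Z$, with the same Jordan type. By Lemma~\ref{constant}, the two lattices $T_\lambda$ are the same sublattice of $T(Y)\oplus T(Z)(-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{K3}]
We first describe the block of $X$. The component of $\tau'$ in $H^4_{prim}$ is the generic vector of $A_{prim}(X)$, so it is zero or non-isotropic. Let $W$ be its orthogonal complement in $H^4_{prim}\otimes\K_X$. Then $W\supset T(X)$ and $\dim W\geq21$. Gromov--Witten invariants are preserved by the monodromy group, which is Zariski dense in the orthogonal group of $H^4_{prim}$ \cite{Be1}. So $\kappa_X$ commutes with $O(W)$. It therefore acts on $W$ by a scalar $\lambda$ and preserves $W^\perp$. In particular $T_\lambda=T(X)$.

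At $\tau'=0$ the characteristic polynomial of $\kappa_X$ is $x^{24}(x^3-3^6Q)$ \cite{Be2}. Multiplicities of roots do not drop under specialization, so $\dim H_\lambda\leq24$. The nilpotent operator $\nu=(\kappa_X-\lambda)|_{H_\lambda}$ vanishes on $W$ and preserves a complement of dimension at most $3$. Hence
\begin{equation}\label{alt}
\rank\nu\leq1,\qquad\text{or}\qquad \nu^2\neq0\ \text{ and }\ \dim H_\lambda=24.
\end{equation}

By weak factorization \cite{AKMW}, $X$ is joined to $\PP^4$ by blow-ups and blow-downs of smooth projective fourfolds along smooth centres. Since $\PP^4$ has no blocks, Lemma~\ref{blocks} shows that the block of $X$ is a block of a surface $S$. By the same lemma we may take $S$ minimal. As $p_g(S)>0$, the class $K_S$ is nef. All genus zero invariants with $\beta\neq0$ vanish, because the virtual dimension $-K_S\cdot\beta-1$ is negative. So $\kappa_S$ is the cup product with $c_1(S)-\tau'$, which is nilpotent. Consequently
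\[
T(X)\cong T(S)(-1),\qquad p_g(S)=1,\qquad \dim H(S)=\dim H_\lambda,
\]
and $\kappa_S$ has the Jordan type of $\nu$.

Noether's formula gives $\dim H(S)=24-8h^{0,1}(S)-K_S^2$. If $\kappa_S^2\neq0$, then $K_S^2>0$ and $\dim H(S)<24$. So the second case of \eqref{alt} is impossible. If $c_1(S)\neq0$ in rational cohomology, then $\kappa_S$ has rank $2$. Hence $K_S$ is numerically trivial, and $S$ is a K3 or an abelian surface. Since $\dim H(S)\geq21$, it is a K3 surface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainB} and its corollaries]
Part (1) is Proposition~\ref{list}. Part (2) follows from Proposition~\ref{general} and Theorem~\ref{K3}.

The orders of the twenty groups are exactly the divisors of $32$ and of $48$. The families of order $32$ and $48$ are single points of the moduli space, represented by the equations in Corollary~\ref{groups}. The last assertion of that corollary follows from Corollary~\ref{sympl} and the first two rows of Table~\ref{table}.

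Finally, suppose that $|\Aut(X)|$ does not divide $6$. If $X\in\cC_{14}\cup\cC_{42}$, then $X$ is rational and has an associated K3 surface. Otherwise $X$ has an Eckardt involution by Proposition~\ref{list}. It then contains a plane, and Singh's theorem gives Corollary~\ref{criterion}.
\end{proof}

\begin{thebibliography}{AKMW}
\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki, J. W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002).
\bibitem[AT]{AT} N. Addington, R. Thomas, \emph{Hodge theory and derived categories of cubic fourfolds}, Duke Math. J. 163 (2014).
\bibitem[Be1]{Be1} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194 (1986).
\bibitem[Be2]{Be2} A. Beauville, \emph{Quantum cohomology of complete intersections}, Mat. Fiz. Anal. Geom. 2 (1995).
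\bibitem[BG]{BG} S. Billi, A. Grossi, \emph{Non-symplectic automorphisms of prime order of O'Grady's tenfolds and cubic fourfolds}, arXiv:2405.05932.
\bibitem[BGM]{BGM} S. Billi, A. Grossi, L. Marquand, \emph{Cubic fourfolds with a symplectic automorphism of prime order}, arXiv:2501.03869.
\bibitem[BRS]{BRS} M. Bolognesi, F. Russo, G. Staglian\`o, \emph{Some loci of rational cubic fourfolds}, Math. Ann. 373 (2019).
\bibitem[CS]{CS} J. H. Conway, N. J. A. Sloane, \emph{Sphere packings, lattices and groups}, 3rd ed., Springer, 1999.
\bibitem[FWZ]{FWZ} J. Fu, S. Wang, Z. Zheng, \emph{Classification of automorphism groups of smooth cubic threefolds and fourfolds}, arXiv:2609.20403.
\bibitem[FZ]{FZ} J. Fu, Z. Zheng, \emph{Automorphism groups of smooth cubic fourfolds through lattice theory}, arXiv:2609.06683.
\bibitem[GL]{GL} V. Gonz\'alez-Aguilera, A. Liendo, \emph{Automorphisms of prime order of smooth cubic $n$-folds}, Arch. Math. 97 (2011).
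\bibitem[Gu]{Gu} J. Gu\'er\'e, \emph{On the irrationality of cubic fourfolds}, arXiv:2603.04518.
\bibitem[Ha]{Ha} B. Hassett, \emph{Special cubic fourfolds}, Compositio Math. 120 (2000).
\bibitem[Ir1]{Ir1} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.
\bibitem[Ir2]{Ir2} H. Iritani, \emph{Notes on the decomposition theorem for blowups}, arXiv:2604.10028.
\bibitem[KKPY]{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.
\bibitem[Ko]{Ko} K. Koike, \emph{Cubic fourfolds with symplectic automorphisms}, arXiv:2409.08448.
\bibitem[LPZ]{LPZ} R. Laza, G. Pearlstein, Z. Zhang, \emph{On the moduli space of pairs consisting of a cubic threefold and a hyperplane}, Adv. Math. 340 (2018).
\bibitem[LZ]{LZ} R. Laza, Z. Zheng, \emph{Automorphisms and periods of cubic fourfolds}, Math. Z. 300 (2022).
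\bibitem[Ma]{Ma} L. Marquand, \emph{Cubic fourfolds with an involution}, Trans. Amer. Math. Soc. 376 (2023).
\bibitem[MM]{MM} L. Marquand, S. Muller, \emph{Finite groups of symplectic birational transformations of IHS manifolds of OG10 type}, preprint, 2024.
\bibitem[OA]{OA} OpenAI, \emph{Irrational cubic fourfolds with geometric K3 categories}, preprint, 2026, github.com/openai/math.
\bibitem[Ou]{Ou} G. Ouchi, \emph{Automorphism groups of cubic fourfolds and K3 categories}, arXiv:1909.11033.
\bibitem[Pe]{Pe} C. Pedrini, \emph{Rational cubic fourfolds with a symplectic group of automorphisms}, arXiv:2509.06817.
\bibitem[RS]{RS} F. Russo, G. Staglian\`o, \emph{Trisecant flops, their associated K3 surfaces and the rationality of some cubic fourfolds}, J. Eur. Math. Soc. 25 (2023).
\bibitem[Si]{Si} S. K. Singh, \emph{Rationality of cubic fourfolds containing a plane}, arXiv:2611.39155.
\bibitem[YZ]{YZ} C. Yu, Z. Zheng, \emph{Moduli spaces of symmetric cubic fourfolds and locally symmetric varieties}, Algebra Number Theory 14 (2020).
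\end{thebibliography}

\end{document}
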